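# Completeness of the conformal spectrum of the $sl(2|1)$ invariant network model and finite-size corrections to all levels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the low-lying spectrum of the spin-1/2 $XXZ$ chain with $\Delta=1/2$ and any real twist consists of the Gaussian conformal towers, with the predicted multiplicities, and of nothing else. No assumption on Bethe roots or on zeros of transfer matrix eigenvalues is made. For every level, primary or descendant, we derive the corrections to the conformal energy with an error bound. Besides the logarithmic term of order $(\ln L)/L^3$, certain degenerate levels have a larger term of order $1/L^2$, whose amplitude is a closed expression in the conformal weights. The results give the full low-lying spectrum of the periodic $sl(n+1|n)$ invariant network models.

## 1 Introduction

Conformal field theory makes two statements about a critical quantum chain of length $L$ [1]. The first is that there are levels of order $1/L$, arranged in towers. The second is that these towers, with definite multiplicities, exhaust the spectrum on this scale. The second is much harder to derive from the lattice, because it concerns all of the exponentially many eigenstates.

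For the Heisenberg chain the Gaussian spectrum was obtained from the Bethe ansatz, numerically [2] and by non-linear integral equations [3]. Such calculations start from an assumed pattern of roots. Rigorous results exist for classes of states with real roots [4,5] and, under hypotheses on the solutions, for the quantum transfer matrix [6]. Recently the six-vertex height function was shown to converge to the Gaussian free field [7], and conformal limits of random-cluster interfaces were announced [8]. To our knowledge, none of these works gives the complete list of levels with multiplicities and corrections.

The point $\Delta=1/2$ corresponds to percolation. The most complete treatment of its excitations is due to Morin-Duchesne, Klümper and Pearce [9]. They obtain the conformal partition functions from a closed set of functional equations, using empirical selection rules for the zeros of the eigenvalues. Logarithmic corrections at this point were found from effective Hamiltonians [10,11]. That approach also predicts that the umklapp operator can act in first order between degenerate levels [2,10,12]. Expansions to higher orders for individual states at another root of unity are given in [13].

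The same chain governs the $sl(2|1)$ invariant network model of the spin quantum Hall transition [14], whose spectrum was predicted by Coulomb gas methods in [15]. Aufgebauer, Brockmann, Nuding, Klümper and Sedrakyan [16] reduced the network Hamiltonian to twisted $XXZ$ sectors. They took the conformal spectrum of these sectors from [3] and calculated a correction of order $(\ln L)/L^3$.

Here we prove that this spectrum is complete, including the multiplicities of all descendants. We also prove the logarithmic correction with an error bound. We find that it is not always the leading correction: infinitely many primary levels of the network model have a term of order $1/L^2$ that is absent from the formula of [16]. The precise statement is (29).

The proof combines the functional equations used in [9], the dilogarithm method [17], and Cardy's use of modular invariance [1]. The main new ingredient is the bound (6), which holds for every eigenstate and replaces all assumptions on zeros. A modular argument then replaces the selection rules.

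In Section 2 we derive a quantization condition for an arbitrary low-lying state. In Section 3 we count the states, and Section 4 treats the network model. A dilogarithm identity and a percolation estimate are proved in the appendix.

## 2 Functional equations and logarithmic corrections

Throughout, $L$ is even and large, $\varphi$ is real, and $c,C$ are positive constants independent of $L$ and of the state. We consider

$$H=\frac{3L}4-\sum_{j=1}^L\Big(\sigma_j^+\sigma_{j+1}^-+\sigma_j^-\sigma_{j+1}^+-\frac14\sigma_j^z\sigma_{j+1}^z\Big),\qquad \sigma^\pm_{L+1}=e^{\pm2i\varphi}\sigma_1^\pm. \tag{1}$$

After a rotation of every second spin, this is the antiferromagnetic chain of [16] with $J=1$ and the bulk energy subtracted. The velocity is $v=3\sqrt3/2$, and $S\in\mathbb Z$ denotes the magnetization.

Let $R(x)$ act as $w_1$ on parallel spins and as $\begin{pmatrix}w_2&w_3\\w_3&w_2\end{pmatrix}$ on antiparallel spins, and put

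$$w_{1,2}=\frac{\sin(\pi/6\mp ix/3)}{\cosh(x/3)},\quad w_3=\frac{\sqrt3/2}{\cosh(x/3)},\quad T(x)=\mathrm{tr}_0\big[e^{i\varphi\sigma_0^z}R_{0L}(x)\cdots R_{01}(x)\big]. \tag{2}$$

The matrices $T(x)$ commute, and a spin flip in the auxiliary space shows that $T(x)^\dagger=T(\bar x)$. By a *state* we mean a member of an orthonormal joint eigenbasis with definite $S$. Its eigenvalue $t(x)$ is a real rational function of $e^{2x/3}$. Its only poles are at $x\equiv3\pi i/2$ modulo $3\pi i$, of order at most $L$. The operator $U=T(i\pi/2)$ is the twisted translation, and (2) gives

$$U^L=e^{2i\varphi S},\qquad H=iv\,U^{-1}T'(i\pi/2),\qquad t(\pm\infty)=2\cos(\varphi\mp2\pi S/3). \tag{3}$$

We write $f^\pm(x)=f(x\pm i\pi/2)$ and $y=t^+t^--1$. We use two known identities, the fusion relation and its closure at this root of unity [9,18]. Both are operator identities, so they hold for every state:

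$$y(x)=O(x^L)\ \ (x\to0),\qquad \prod_{k=-1}^{1}t(x+ik\pi)=\sum_{k=-1}^{1}t(x+ik\pi)+2\cos3\varphi. \tag{4}$$

The normalization can be checked against Baxter's equation, which here reads $t(x)q(x)=e^{i\varphi}q(x+2\pi i)+e^{-i\varphi}q(x-2\pi i)$ with the $6\pi i$-periodic function $q=\cosh^L(x/3)\,Q(x)$.

Put $D(r)=1+2r\cos3\varphi+r^2$ and $\tilde y=y\coth^L(x/2)$. The function $\tilde y$ is analytic for $|\mathrm{Im}\,x|<2\pi$, and (4) implies

$$\tilde y^+\tilde y^-=y^+y^-=D(t),\qquad y(x)\,t(x+\tfrac{3\pi i}2)=t^++t^-+2\cos3\varphi=\frac{D(t^-)+y}{t^-}. \tag{5}$$

*Bounds for all states.* Write $x=\xi+i\vartheta$ and $\rho(x)=e^{|\xi|}/L$, and let $\Sigma$ be the strip $|\vartheta|\le\pi/2$. On the upper boundary of $\Sigma$ the matrix $R$ is unitary, so $|t|\le2$ there. By reality and the maximum principle, $|t|\le2$ in all of $\Sigma$. For real $x$, (5) now gives $|\tilde y^\pm|^2=D(t)\le9$. The maximum principle for $\tilde y$ yields

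$$|t(x)|\le2,\qquad |y(x)|\le3\,|\tanh(x/2)|^L\le3e^{-\cos\vartheta/\rho(x)}\qquad(x\in\Sigma). \tag{6}$$

The last step uses $|\tanh(x/2)|\le\exp(-\cos\vartheta/\cosh\xi)$.

For $g=t$, or $g=\tilde y\not\equiv0$, with zeros $x_j=\xi_j+i\vartheta_j$ in the interior of $\Sigma$, the Poisson–Jensen formula reads

$$g(x)=\pm\prod_j\tanh\frac{x-x_j}2\;\exp\int_{-\infty}^\infty\frac{\ln|g^+(s)|^2}{2\pi\cosh(x-s)}\,ds. \tag{7}$$

Taking $g=t$ and using (3), we obtain the energy

$$\frac Ev=\sum_j\mathrm{Re}\frac1{\cosh x_j}-\int_{-\infty}^\infty\frac{\cosh s}{2\pi\sinh^2s}\ln(1+y(s))\,ds.$$

Each zero contributes a positive amount. By (6), the region where $y>0$ contributes $O(1/L)$. Hence

$$\sum_j\mathrm{Re}\frac1{\cosh x_j}+\int_{-\infty}^\infty\frac{\cosh s}{2\pi\sinh^2s}\,|\ln(1+y)|\,ds\le\frac Ev+\frac CL, \tag{8}$$

and in particular $E\ge-C/L$.

At a zero of $t$ we have $y(x_j\pm i\pi/2)=-1$. So (6) forces either $|\vartheta_j|\le\pi/4$ or $\rho(x_j)\ge c$. In both cases

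$$\frac{\cos\vartheta_j}{\cosh\xi_j}\le\mathrm{Re}\frac1{\cosh x_j}\le\frac{2\cos\vartheta_j}{\cosh\xi_j}. \tag{9}$$

Moreover $\cosh s/\sinh^2s\le2/\cosh s$ for $|s|\ge1$, while the range $|s|\le1$ contributes an exponentially small amount to $E$. Comparing (7) with the energy term by term gives

$$\ln|t(0)|\le\frac CL-\frac E{2v},\qquad \ln|t(x)|\le\frac CL\quad(|x|\le1). \tag{10}$$

*Low-lying states.* For the rest of this section let $E\le K/L$. Constants may now depend on $K$. By (8) and (9), the zeros with $|\vartheta_j|\le\pi/4$ also satisfy $\rho(x_j)\ge c$. Thus all zeros of $t$ have $|\xi_j|\ge\Lambda:=\ln(\rho_0L)$ for a small constant $\rho_0$.

We call the zeros and the part of the integral in (7) that lie beyond $\pm\Lambda$ *outer*. Up to a constant, the outer terms on the right contribute $-\sum_{k\ \rm odd}c_ke^{kx}$ to $\ln g$, where

$$c_k=\frac2k\sum_{\xi_j\ge\Lambda}\mathrm{Re}\,e^{-kx_j}-\frac1\pi\int_\Lambda^\infty e^{-ks}\ln|g^+|^2ds,\qquad |c_k|\le\hat c\,e^{-(k-1)\Lambda}. \tag{11}$$

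Here $\hat c$ is $c_1$ with $-\ln|g^+|^2$ replaced by its modulus. The inequality follows from $|\cos k\vartheta|\le k\cos\vartheta$ for odd $k$. The outer terms on the left are analogous. For $g=t$, (8) gives $\hat c=O(1/L)$, so the terms with $k\ge3$ are $O(\rho^3)$ when $\rho\le\rho_0/2$.

In the remaining integral, $\ln(1+y(s))$ is analytic and $O(e^{-1/(2\rho(s))})$ for $|\mathrm{Im}\,s|\le\pi/4$. When $x$ is near the boundary of $\Sigma$, we use this to bend the contour away from the nearest pole of the kernel. For $\pm s>0$ the kernel then equals $e^{\pm(x-s)}/\pi+O(|e^{\pm3(x-s)}|)$, and the error integrates to $O(\rho(x)^3)$. After decreasing $\rho_0$ we have, with a sign $\epsilon=\pm1$,

$$t=\epsilon\,e^{A},\qquad A(x)=-a_+e^x-a_-e^{-x}+O(\rho^3)\qquad(\rho\le\rho_0). \tag{12}$$

This holds in $\Sigma$, and by $t^+t^-=1+y$ also for $|\vartheta|\le3\pi/4$. The coefficients are real and $O(1/L)$. Explicitly,

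$$a_\pm=2\sum_{\pm\xi_j>0}e^{\mp x_j}-\frac1\pi\int_0^\infty e^{-s}\ln(1+y(\pm s))\,ds\ \ge\ -\frac3{2\pi L}, \tag{13}$$

where we used (6) and $\tanh(s/2)\le\exp(-2e^{-s})$. From (3) and (12),

$$E=v(a_++a_-)+O(L^{-3}),\qquad U=\epsilon\,e^{-i(a_+-a_-)+O(L^{-3})}. \tag{14}$$

*The function $y$.* We have $D(t)=e^A\big(D(\epsilon)+4\sinh^2(A/2)\big)$. Fix $c_0>0$ and consider a non-resonant and a resonant case:

$$\text{(N)}\ \ D(\epsilon)\ge c_0,\qquad\qquad\text{(R)}\ \ D(\epsilon)\le L^{-6}\ \text{ and }\ La_\pm\ge c_0. \tag{15}$$

In case (N) put $s_0=0$ and $g_0=D(\epsilon)^{1/2}$. In case (R) put

$$\mu=\sqrt{a_+a_-},\qquad s_0=\tfrac12\ln(a_-/a_+),\qquad g_0(x)=2\mu\,(1+\cosh(x-s_0)),$$

so that $g_0^+g_0^-=(a_+e^x+a_-e^{-x})^2$. Decrease $\rho_0$, and with it $\Lambda$, once more, depending on $c_0$. In both cases

$$\ln\frac{D(t(s))}{g_0^+g_0^-(s)}=-a_+e^s-a_-e^{-s}+O(\rho^2)\qquad(\rho\le\rho_0,\ |\mathrm{Im}\,s|\le\pi/4). \tag{16}$$

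By (5), a zero of $\tilde y$ in $\Sigma$ is a zero of $D(t^-)$ of at least the same order. In case (N) there is no such zero with $\rho\le\rho_0$. In case (R) we have $A^-=2i\mu\sinh(x-s_0)+O(\rho^3)$. By Rouché's theorem, $D(t^-)$ then has exactly two zeros with $\rho\le\rho_0$ and $-\pi/4\le\vartheta\le\pi/2$, both at $s_0+O(L^{-2})$. By reality, the number of zeros of $\tilde y$ in $\Sigma\cap\{\rho\le\rho_0\}$ is therefore $1+\zeta$ with $\zeta\in\{-1,0,1\}$. In case (N) we set $\zeta=0$.

We also have to control the outer zeros of $\tilde y$, which do not appear in the energy. Apply (7) and (11) to $g=\tilde y/3$. Since $\ln|g^+|^2\le0$, the leading coefficients on the right and on the left equal the respective $\hat c$. Call them $b_\pm\ge0$. We claim that $b_\pm=O(1/L)$.

By symmetry assume $b_+\ge b_-$. Let $\xi_1=\ln(\rho_1L)$ with a constant $\rho_1\ll\rho_0$, and put $\beta=b_+e^{\xi_1}$. For $\xi_1\le\xi\le\xi_1+2$, the factor $\tanh^L(x/2)$, the inner zeros and the inner integral each contribute $O(1)$ to $\ln|y|$. Hence (11) gives

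$$|y(\xi_1+i\vartheta)|\ge ce^{-2\beta}\quad(|\vartheta|\le\pi/2),\qquad |y(\xi_1+2)|\le Ce^{-3\beta}.$$

On the line $\xi=\xi_1$, the relation $t^+t^-=1+y$ together with (6) and (12) bounds $t$ by a constant for $|\vartheta|\le\pi$. On the rest of a period, (5) gives $|t|\le Ce^{2\beta}$. Since $t$ is analytic in the variable $e^{-2x/3}$ inside the unit disc, the bound $Ce^{2\beta}$ holds for all $\xi\ge\xi_1$.

At $x=\xi_1+2$, on the other hand, we have $|D(t^-)|\ge c\rho_1^2\ge2|y|$ if $\rho_1$ is small. So (5) gives $|t(x+3\pi i/2)|\ge ce^{3\beta}$. Therefore $\beta=O(1)$, which proves the claim.

Now apply (7) to $\tilde y/g_0$ and differentiate at a point of $\Sigma$ with $\xi=\xi_0:=|s_0|+1$, bending the contour as before. The outer terms and the error in (16) contribute $O(1/L)$. The main term of (16) produces the logarithm, because

$$\int_{-\Lambda}^\Lambda\frac{e^{\pm s}\,ds}{2\pi\cosh(x-s)}=\frac{e^{\pm x}}{\pi}\ln L+O(1),$$

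and likewise for the derivative in $x$. We obtain

$$\frac{y'}y=\frac L{\sinh x}+\left[\frac{\cosh(x-s_0)+\zeta}{\sinh(x-s_0)}\right]_{\rm R}-\frac{\ln L}\pi\big(a_+e^x-a_-e^{-x}\big)+O(1/L). \tag{17}$$

Terms marked R are present only in case (R).

*The quantization condition.* For real $\xi>0$ let $A_\xi$ be the branch of $\ln(\pm t)$ that is real at $\xi$, continued vertically. Define

$$W(\xi)=-2\,\mathrm{Re}\int_\xi^{\xi+i\pi/2}A_\xi^-(s)\,\frac{y'(s)}{y(s)}\,ds,\qquad \mathcal D(y,t)=\int_0^y\ln(1+r)\frac{dr}r-\int_0^t\ln|r|\,d\ln D(r),$$

$$4\pi^2\hat h_+=W(\xi_0)-\mathcal D\big(y(\xi_0),t(\xi_0)\big)+\mathcal D(0,\epsilon). \tag{18}$$

Define $\hat h_-$ in the same way from $t(-x)$. In the appendix we show that, for $6\varphi/\pi\notin\mathbb Z$ and any pattern of outer zeros, these numbers are exactly quantized:

$$\hat h_\pm=\frac{p_\pm^2-1}{24}+n_\pm,\qquad p_\pm=2S\pm3\Big(m_\pm-\frac\varphi\pi\Big)=O(L), \tag{19}$$

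with integers $n_\pm,m_\pm$ and $(-1)^{m_\pm}=\epsilon$.

We can also evaluate (18) from (12) and (17). Put $f(s)=a_+e^s-a_-e^{-s}$, so that $A^-=if+O(L^{-3})$. Then

$$\begin{aligned}W(\xi_0)&=\int_{-\pi/2}^{\pi/2}\Big(f\,\frac{y'}y\Big)(\xi_0+i\vartheta)\,d\vartheta+O(L^{-2})\\&=2\pi La_++\big[4\mu\cosh(\xi_0-s_0)+2\pi\zeta\mu\big]_{\rm R}+2a_+a_-\ln L+O(L^{-2}).\end{aligned}$$

Up to an exponentially small term, $\mathcal D(y,t)-\mathcal D(0,\epsilon)=-\int_0^{A(\xi_0)}A\,d\ln D$. In case (N) this is $O(L^{-2})$. In case (R) it is $-2A(\xi_0)+O(L^{-2})$, which cancels the hyperbolic cosine in (18). The result is

$$4\pi^2\hat h_\pm=2\pi La_\pm+2\pi\zeta\sqrt{a_+a_-}+2a_+a_-\ln L+O(L^{-2}).$$

Solving for $a_\pm$ gives

$$\frac{La_\pm}{2\pi}=\hat h_\pm-\zeta\,\frac{(\hat h_+\hat h_-)^{1/2}}L-2\hat h_+\hat h_-\frac{\ln L}{L^2}+O(L^{-2}). \tag{20}$$

## 3 Multiplicities of the low-lying eigenvalues of the Heisenberg chain

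By Rellich's theorem [19], applied successively to members of the commuting family, the states can be chosen analytic in $\varphi$. We call them *branches*.

If the twist is spread evenly over the bonds by a gauge transformation, then $\|\partial_\varphi^2H\|\le C/L$, also for $|\mathrm{Im}\,\varphi|\le1$. Expanding the inequality $H(\varphi\pm1)\ge-C/L$ gives, in this gauge,

$$\pm\partial_\varphi H\le H+C/L. \tag{21}$$

Thus $|\partial_\varphi E|\le E+C/L$ along a branch. A branch that is low-lying at one twist is low-lying on any bounded interval, and $LE$ is uniformly Lipschitz there.

*Labels.* Let $I$ be a compact interval on which a low-lying branch satisfies (N). This holds for all low-lying branches if $I$ avoids $\frac\pi3\mathbb Z$. The functions $\hat h_\pm(\varphi)$ are real analytic on $I$. By (19), outside a finite set each of them agrees pointwise with one of countably many quadratic polynomials. It therefore agrees with one of them identically.

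By (3), (14) and (20), $\hat h_+-\hat h_-+S\varphi/\pi$ is within $O(L^{-2})$ of an integer on $I$. This function is linear with slope $-3(m_+-m_-)/(4\pi)$, so $m_+=m_-=:m$. Each low-lying branch thus carries a *label* $(S,m,n_+,n_-)\in\mathbb Z^4$, with

$$h_\pm=\frac{p_\pm^2-1}{24}+n_\pm,\qquad p_\pm=2S\pm3\Big(m-\frac\varphi\pi\Big),\qquad U=(-1)^me^{-2\pi i(h_+-h_-)/L}. \tag{22}$$

The formula for $U$ is exact, because $U^L$ is fixed by (3). Since $h_\pm$ are bounded on $I$, only finitely many labels occur for a given $K$.

Fix an interval $I$ that avoids $\frac\pi3\mathbb Z$, and let $N_L(S,m,n_+,n_-)$ be the number of branches with a given label. We determine these numbers from the torus partition function.

*Convergence of traces.* For even $M$ write $\mathrm{Tr}_S\,T(x)^M=\sum_{S'}Z^{S,S'}_{L,M}(x)\,e^{2i\varphi S'}$, where $S'$ is the magnetization of the $M$ auxiliary spins. As $R$ is symmetric in its two spaces,

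$$Z^{S,S'}_{L,M}(x)=Z^{S',S}_{M,L}(x). \tag{23}$$

At $x=0$ the model is critical bond percolation. In the appendix we deduce that, for $M/L$ in a compact subset of $(0,\infty)$,

$$\sum_Se^{|S|}\,\mathrm{Tr}_S\,T(0)^M\le C,\qquad \sum_{S,S'}Z^{S,S'}_{L,M}(0)\cos\frac{2\pi\gcd(S,S')}3=1. \tag{24}$$

The bound extends to small real $x$. By (6) there is a constant $r_0<1/3$ such that every $t$ varies by less than $e^{-5}$ on the disc $|x|\le3r_0$. If $|t(0)|\le e^{-5}$, then $|t(x)|\le e^{-4}$ there. Otherwise $C/L-\ln|t|$ is non-negative and harmonic on the disc, by (10). Harnack's inequality then gives $|t(x)|\le e^{C/L}|t(0)|^{1/2}$ for $|x|\le r_0$.

Let $x\in[-r_0,r_0]$ and $1/2\le M/L\le2$. States of the first kind contribute at most $2^Le^{L/2}e^{-2L}\to0$ to $\sum_Se^{|S|}\mathrm{Tr}_S\,T(x)^M$. For the others we split off from $|t(0)|^{M/2}$ an even power close to $L/8$, to which (24) applies, and bound the rest by (10). So the sum is bounded, and states with $E>K/L$ contribute at most $Ce^{-cK}+o(1)$, with $c,C$ independent of $K$.

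Two consequences follow. Each $N_L(S,m,n_+,n_-)$ is bounded in $L$. By (23), $|Z^{S,S'}_{L,M}(x)|\le Ce^{-\max(|S|,|S'|)}$, so the traces are bounded analytic functions in the strip $|\mathrm{Im}\,\varphi|\le1/4$.

Take a subsequence along which $N_L\to N$ for every label, and let $M/L\to\delta\in(1/2,2)$. Put $\tau_\pm=i\delta e^{\pm x}$ and $q_\pm=e^{2\pi i\tau_\pm}\in(0,1)$. By (12), (20) and the tail bound, for $\varphi\in I$,

$$\mathrm{Tr}_S\,T(x)^M\to\sum_mf_{S,m}\;q_+^{(p_+^2-1)/24}q_-^{(p_-^2-1)/24},\qquad f_{S,m}=\sum_{n_\pm}N(S,m,n_+,n_-)\,q_+^{n_+}q_-^{n_-}. \tag{25}$$

By Vitali's theorem the traces converge in the whole strip, to an analytic $\pi$-periodic function. Up to a Gaussian factor in $\varphi$, the sum over $m$ is a Laurent series in $e^{3\delta\varphi\cosh x}$ with non-negative coefficients. By Pringsheim's theorem it converges for all real $\varphi$, since its sum has no singularity there.

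Periodicity now gives $f_{S,m}=f_{S,m+1}$ on an open set of $(q_+,q_-)$. So $N$ does not depend on $m$. By (13), every label that occurs has $h_\pm\ge-3/(4\pi^2)$ on $I$. Choosing $m$ with $|p_+|\le3/2$, or with $|p_-|\le3/2$, we conclude that $n_\pm\ge0$. The series $f_S=f_{S,m}$ converges for all $|q_\pm|<1$, by (24) with small $M/L$ and Fatou's lemma.

*Modular invariance.* Define the power series

$$F_S(\tau_+,\tau_-)=f_S\prod_{k\ge1}(1-q_+^k)(1-q_-^k).$$

Poisson summation over $m$ in (25) gives $Z^{S,S'}_{L,M}(x)\to F_S\,G^{S,S'}(\delta,x)$, where

$$G^{S,S'}(\delta,x)=\frac{\sqrt{2/(3\delta\cosh x)}}{\eta(\tau_+)\eta(\tau_-)}\exp\Big[-\frac{2\pi}{3\cosh x}\Big(\delta S^2+\frac{S'^2}\delta+2iSS'\sinh x\Big)\Big] \tag{26}$$

and $\eta$ is Dedekind's function. The substitution $\delta\to1/\delta$ sends $\tau_\pm$ to $-1/\tau_\mp$ and multiplies $\eta(\tau_+)\eta(\tau_-)$ by $\delta$. Hence $G^{S,S'}(\delta,x)=G^{S',S}(1/\delta,x)\ne0$. Pass to a further subsequence along which $N_M$ converges too, with associated series $\tilde F$. Then (23) gives

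$$F_S(\tau_+,\tau_-)=\tilde F_{S'}(-1/\tau_-,-1/\tau_+). \tag{27}$$

This removes the dependence on the subsequence. Suppose that $N_L\ne N_{L+2}$ for some label and infinitely many $L$. Choose among these a subsequence along which both $N_L$ and $N_{L+2}$ converge for all labels. For each $\delta$ the same sequence $M$ serves for $L$ and for $L+2$. By (27) the two limiting series agree on an open set, which is a contradiction. Every $N_L$ is therefore eventually constant, and $\tilde F=F$.

By (27), $F=F_S$ is independent of $S$, and the identity extends analytically to all $\tau_\pm$ in the upper half-plane. The function $F$ has period 1 in each variable separately. Conjugating $\tau_-\to\tau_-+1$ by the involution in (27) gives $\tau_+\to\tau_+/(1-\tau_+)$ at fixed $\tau_-$. Together with $\tau_+\to\tau_++1$, this generates the modular group.

A holomorphic modular function that is bounded at the cusp is constant. The same argument applies to $\tau_-$, so $F$ is a number. The sum rule in (24) now gives

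$$F\sum_{S,S'}G^{S,S'}(\delta,0)\cos\frac{2\pi\gcd(S,S')}3=1,$$

which extends analytically to all $\delta>0$. Let $\delta\to\infty$ and put $q=e^{-2\pi\delta}$. The terms with $S=0$ add up to $\eta(i\delta)^{-2}\sum_mq^{(3m-1)^2/12}\to1$. The others are bounded by $\eta(i\delta)^{-2}\sum_{S\ne0,m}q^{(4S^2+9m^2)/12}\to0$. Hence $F=1$. With $P(n)$ the number of partitions of $n$, this says that

$$N_L(S,m,n_+,n_-)=P(n_+)P(n_-)\qquad\text{for all large }L. \tag{28}$$

*Resonant levels.* It remains to treat $\varphi_0\in\frac\pi3\mathbb Z$. We label the branches on $[\varphi_0+r',\varphi_0+\pi/6]$. For large $L$ the labels do not depend on the small number $r'>0$. If $D(\epsilon)\ne0$ at $\varphi_0$, case (N) extends to $\varphi_0$ and nothing changes. The condition $D(\epsilon)=0$ means that $p_\pm$ are odd integers. We call such a label *resonant*. Its weights $h_\pm$ at $\varphi_0$ are non-negative multiples of $1/3$.

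The formula for $U$ in (22) persists by analyticity. Since $LE$ is Lipschitz and $r'$ is arbitrary, (14) gives $La_\pm/2\pi\to h_\pm$ at $\varphi_0$ and at $\varphi_0+L^{-4}$. If $h_+h_-\ne0$, case (R) applies at the latter twist. There (19) gives $\hat h_\pm\in\frac13\mathbb Z+O(L^{-3})$, and then (20) forces $\hat h_\pm=h_\pm+O(L^{-3})$. By (21), the resulting expansion of $E$ also holds at $\varphi_0$.

Next consider the *cluster* of all resonant states with the same $S,h_+,h_-$ at $\varphi_0$. We work in the gauge of (21), with fixed magnetization and lattice momentum. A fixed circle separates the cluster's eigenvalues $\lambda_j$ of $\mathcal H=LH/(2\pi v)$ from the others. Put $B=\mathcal H(\varphi_0)+C\ge1$. By (21), for complex $\varphi$ near $\varphi_0$,

$$\big\|B^{-1/2}\big(\mathcal H(\varphi)-\mathcal H(\varphi_0)\big)B^{-1/2}\big\|\le C|\varphi-\varphi_0|.$$

So the Neumann series for the resolvent on the circle converges in a disc $|\varphi-\varphi_0|\le r$ independent of $L$. The power sums of the $\lambda_j$ are analytic and bounded in this disc.

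Let $\lambda_j^0(\varphi)=h_++h_--4h_+h_-(\ln L)/L^2$, computed from the label of branch $j$. By case (N), $\sum_j(\lambda_j-\lambda_j^0)=O(L^{-2})$ on the slit $[\varphi_0+r',\varphi_0+r]$. The harmonic measure of the slit seen from the centre tends to 1 as $r'\to0$. By the two-constants theorem the sum is $O(L^{-2+o(1)})$ at $\varphi_0$. If $h_+h_-\ne0$, the values of $\zeta$ in the cluster therefore add up to zero.

If $h_-=0$, then $p_-=\pm1$ and $n_-=0$. As $p_-$ is fixed modulo 6 within the cluster, all its branches have the same label. The same argument then applies to $\sum_j(\lambda_j-\lambda^0)^2$, and shows that each $\lambda_j-\lambda^0$ is $O(L^{-2+o(1)})$ at $\varphi_0$. The case $h_+=0$ is identical. We have proved the following.

**Result.** *Fix a real $\varphi$. For $S,m\in\mathbb Z$ and integers $n_\pm\ge0$ define $h_\pm$ by (22), and fix $X$ different from all values of $h_++h_-$. For large even $L$, the eigenstates of (1) with $E<2\pi vX/L$ consist of exactly $P(n_+)P(n_-)$ states for each label with $h_++h_-<X$. They have magnetization $S$, the translation eigenvalue in (22), and energy*

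$$E=\frac{2\pi v}L\left[h_++h_--2\zeta\,\frac{\sqrt{h_+h_-}}L-4h_+h_-\frac{\ln L}{L^2}+O(L^{-2})\right]. \tag{29}$$

*Here $\zeta=0$ unless $p_\pm$ are odd integers. If they are odd and $h_+h_-\ne0$, then $\zeta\in\{0,\pm1\}$, and the values $+1$ and $-1$ occur equally often in each cluster. If they are odd and $h_+h_-=0$, both corrections vanish and the error in the bracket is $O(L^{-2+o(1)})$.*

In the notation of [16], $4h_+h_-=(1/12-x)^2-s^2$. So for non-resonant primary states (29) confirms the formula found there.

The term of order $1/L^2$ does occur. Reversing the chain and flipping all spins sends $T(x)$ to $T(-x)$, and hence the label $(0,m,n_+,n_-)$ to $(0,m,n_-,n_+)$. By (28) the branch $(0,m,0,0)$ is unique, so its eigenvalue $t$ is even. Then $\tilde y$ has an even number of zeros in $\Sigma\cap\{\rho\le\rho_0\}$. Thus

$$\zeta=\pm1\quad\text{for every resonant label }(0,m,0,0)\text{ with }h_\pm\ne0. \tag{30}$$

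For these states the new term amounts to replacing $L$ by $L\pm1$ in the conformal energy. This is consistent with the lattice supersymmetry that relates chains of neighbouring lengths [20].

## 4 The $sl(2|1)$-invariant network model: low-lying levels

The Hamiltonian of the periodic $sl(n+1|n)$ network model is $\sum_{j=1}^L(1-e_j)$. The $e_j$ are Temperley–Lieb generators of loop weight 1, acting on $d=2n+1$ states per site.

We use the decomposition established in [16], which builds on [21]. The eigenvalues, with algebraic multiplicities, are those of (1) in the following sectors. The sector $S=0$, $\varphi=\pi/3$ occurs once. For $1\le S\le L/2$ and $0\le l<S$, the sector with magnetization $S$ and twist $\varphi=\pi l/S$ occurs $\mathcal M(S,l)$ times. Written as a Fourier sum, the orbit count of [16] is

$$\mathcal M(S,l)=\frac1S\sum_{j=1}^Se^{-2\pi ijl/S}\,\omega_j,\qquad \omega_j=\begin{cases}\alpha^{2g}+\alpha^{-2g},&S/g\text{ odd},\\ 2\cos(2\pi g/3),&S/g\text{ even},\end{cases} \tag{31}$$

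where $g=\gcd(j,S)$ and $\alpha+\alpha^{-1}=d$.

The number of sectors grows with $L$, but only finitely many are low-lying. Indeed, a state with $E\le K/L$ has $t(0)^L\ge c$ by (12), so (24) bounds $|S|$ uniformly in $\varphi$ and $L$.

The result of Section 3 therefore gives the entire spectrum below $2\pi vX/L$. It consists of the levels (29) with

$$h_\pm=\frac{\big(2S\pm3(m-l/S)\big)^2-1}{24}+n_\pm\quad(S\ge1),\qquad h_\pm=\frac{(3m-1)^2-1}{24}+n_\pm\quad(S=0). \tag{32}$$

The multiplicities are $\mathcal M(S,l)P(n_+)P(n_-)$ and $P(n_+)P(n_-)$, respectively.

For $sl(2|1)$ we have $\mathcal M(1,0)=7$ and $\mathcal M(2,0)=23$. Above the single ground state, the lowest excitations are $1+7=8$ states with $h_\pm=1/8$. The weights $h_\pm=5/8$, which determine the localization exponent $4/3$ of [14], belong to $1+23=24$ states. The two energies are

$$\frac{2\pi v}L\Big[\frac14-\frac{\ln L}{16L^2}+O(L^{-2})\Big],\qquad \frac{2\pi v}L\Big[\frac54-\frac{25\ln L}{16L^2}+O(L^{-2})\Big].$$

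The resonant levels are those with $3(m-l/S)$ an odd integer, and those with $S=0$ and $m$ even. By (30), every primary level with $S=0$ and even $m\ne0$ has a correction of order $1/L^2$.

The first example has $h_+=h_-=1$. Its cluster consists of the two states $(m,n_+,n_-)=(2,0,0)$ and $(0,1,1)$. Their values of $\zeta$ are opposite, so their energies are

$$E=\frac{4\pi v}L\Big[1\pm\frac1L-\frac{2\ln L}{L^2}+O(L^{-2})\Big]. \tag{33}$$

The splitting $12\sqrt3\,\pi/L^2$ dominates the logarithmic term.

## 5 Conclusion

We have shown that the Gaussian towers exhaust the low-lying spectrum of the twisted $XXZ$ chain at $\Delta=1/2$, and hence of the periodic supersymmetric network models. The proof has two parts. Unitarity and the functional equations force every low-lying state to satisfy a quantization condition, which also yields the corrections in (29). The symmetry of the torus partition function then fixes the multiplicities.

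Several questions remain open. We have not determined how many states in a general resonant cluster have $\zeta\ne0$. Our multiplicities are algebraic, and they say nothing about the Jordan blocks of the network Hamiltonian. Finally, the sector $S=0$ of the $\pi$-twisted network model requires an imaginary $\varphi$, for which the proof of (6) does not apply.

## Appendix

We first prove (19). Let $6\varphi/\pi\notin\mathbb Z$. The shift $\varphi\to\varphi+\pi$ changes the sign of $t$ and leaves (18) invariant, so we may assume $\epsilon=1$.

For all but finitely many $\xi\ge\xi_0$, the segment $[\xi,\xi+i\pi/2]$ contains no zero of $t^-$ or $y$. At such $\xi$, the relations $|t^-|^2=1+y$ and $|y^+|^2=D(t)$ give

$$W'(\xi)=\ln(1+y)\frac{y'}y-\ln|t|\,\big(\ln D(t)\big)'=\frac d{d\xi}\mathcal D(y,t).$$

The function $\mathcal D(y(\xi),t(\xi))$ is continuous, so it remains to find the jumps of $W$.

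At a zero of $t^-$ we have $y=-1$. At a zero of $y$ we have $t^-=-e^{\pm3i\varphi}$, by (5). The upper end of the segment is never a zero of $y$, since $D>0$ on the real line. With $\theta=\mathrm{Im}\,A_\xi^-$ and $\psi=\arg y$,

$$W=2\int\theta\,d\psi-2\int\ln|t^-|\,d\ln|y|.$$

The second integral is continuous in $\xi$, because $\ln|t^-|$ vanishes at the zeros of $y$. Denote limits from the right and from the left at an exceptional $\xi$ by the subscripts $>$ and $<$. The jump of $W$ is

$$2\int(\theta_>-\theta_<)\,d\psi_>+2\int\theta_<\,(d\psi_>-d\psi_<).$$

In the first term, $(\theta_>-\theta_<)/\pi$ is an integer-valued step function with steps at zeros of $t^-$. Its values are odd exactly when $t$ changes sign at $\xi$. It vanishes on the top piece unless $t(\xi)=0$, in which case $y=-1$ at the upper end. Between two points with $y=-1$, $\psi$ changes by a multiple of $2\pi$. So modulo $4\pi^2$ only the lowest piece counts. It gives $2\pi^2$ if $t$ changes sign and $y(\xi+0)>0$, and zero otherwise.

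In the second term, $d\psi_>-d\psi_<$ consists of point masses at the zeros of $y$. Up to sign, the mass is $2\pi$ times the order at an interior zero and $\pi$ times the order at the real end. At these points $\theta_<\equiv\pm(3\varphi+\pi)$ modulo $2\pi$, with an extra $\pi$ if $t(\xi-0)<0$. Let

$$\Gamma=4\pi^2\mathbb Z+2\pi(3\varphi+\pi)\mathbb Z.$$

Modulo $\Gamma$, the second term is $2\pi^2$ if $y$ changes sign and $t(\xi-0)<0$, and zero otherwise.

Let $\chi(\xi)=1$ if $t(\xi)<0<y(\xi)$, and $\chi(\xi)=0$ otherwise. The two rules together show that $W-\mathcal D-2\pi^2\chi$ is constant modulo $\Gamma$. The accumulated coefficient of $2\pi(3\varphi+\pi)$ is $O(L)$, as $y$ has at most $2L$ zeros per period. At $\xi_0$ we have $\chi=0$.

Now write $t(+\infty)=2\cos\phi$ with $0<\phi<\pi$. By (3), $\phi$ may replace $\varphi$ in the definitions of $D$ and $\Gamma$. At $\xi=\infty$ we have $W=0$, $1+y=t^2$ and $D(t)=y^2$. Integrating the second term of $\mathcal D$ by parts and differentiating in $\phi$ gives

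$$\frac{d\mathcal D_\infty}{d\phi}=-6\sin3\phi\int_0^t\frac{dr}{D(r)}=-6\,\mathrm{Arg}\big(1+te^{3i\phi}\big)=-6\,\mathrm{Arg}\big(ye^{2i\phi}\big).$$

At $\phi=\pi/2$ we have $\mathcal D_\infty=-\pi^2/6$. On the three thirds of $(0,\pi)$, $\mathcal D_\infty$ is therefore

$$\frac{\pi^2}3-6\phi^2,\qquad-\frac{\pi^2}6-6\Big(\phi-\frac\pi2\Big)^2,\qquad\frac{\pi^2}3-6(\phi-\pi)^2,$$

and $\chi_\infty=1$ only on the last. In all three cases $\mathcal D_\infty+2\pi^2\chi_\infty\equiv\pi^2/3-6\phi^2$ modulo $\Gamma$. Similarly,

$$\mathcal D(0,1)=2\sum_{k\ge1}(-1)^{k-1}\frac{\cos3k\phi}{k^2}\equiv\frac{\pi^2}6-\frac92\phi^2\pmod\Gamma.$$

Hence $4\pi^2\hat h_+\equiv\frac32\phi^2-\frac{\pi^2}6$ modulo $\Gamma$. Modulo $4\pi^2$, adding $2\pi k(3\phi+\pi)$ is the same as replacing $\phi$ by $\phi+2\pi k$. So $\hat h_+\in(p^2-1)/24+\mathbb Z$ with $p=3\phi/\pi+6k$ and $k=O(L)$. By (3), this is (19) with even $m_+$. The proof for $\hat h_-$ is the same with $S\to-S$.

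Finally we prove (24). At $x=0$ the weights are $(1/2,1/2,\sqrt3/2)$. Following [22], split each vertex independently into two arcs, in either way with probability $1/2$. Orient the resulting loops, and give each quarter turn the weight $e^{\pm i\pi/12}$. This reproduces the vertex weights. A contractible loop has total weight $2\cos(\pi/3)=1$, and a non-contractible loop has weight 1 for each orientation.

Thus $Z^{S,S'}_{L,M}(0)$ is the expected number of orientations of the non-contractible loops that have fluxes $(2S,2S')$. The loops are the hulls of critical bond percolation on the torus.

Suppose there are $k$ non-contractible loops. Up to sign they share a primitive homology class $(u_1,u_2)$. An orientation with excess $j$ in one direction has $(|2S|,|2S'|)=|j|\,(|u_1|,|u_2|)$, so $|j|=2\gcd(S,S')$. Summing $\cos(\pi j/3)$ over orientations gives $(2\cos\frac\pi3)^k=1$. This is the sum rule in (24), which goes back to [23].

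The bound uses a standard argument for the number of crossing clusters, cf. [24]. Let $\ell=\min(L,M)$, and let $\mathcal N$ be the maximal number of edge-disjoint open paths with ends at least $\ell/4$ apart. A horizontal or a vertical band of width $\ell/2$ is traversed by at least $k\max|u_i|$ disjoint arcs of loops. Each arc has an open path along one side, and each region between consecutive arcs borders two of them. So $k\max|u_i|\le2\mathcal N$, and

$$\sum_Se^{|S|}\,\mathrm{Tr}_S\,T(0)^M\le\mathbb E\big[2^ke^{k|u_1|/2}\big]\le\mathbb E\big[16^{\mathcal N}\big].$$

Cover the torus by $b$ boxes whose side is a small fixed fraction of $\ell$. The number $b$ is bounded when $M/L$ lies in a compact set. By the Russo–Seymour–Welsh estimates [25], the fraction can be chosen so that such a path starts in a given box with probability at most $1/32$. Summing over the distributions of $n$ starting points among the boxes, the van den Berg–Kesten inequality [25] gives

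$$\mathbb P(\mathcal N\ge n)\le\binom{n+b-1}{n}32^{-n}.$$

Therefore $\mathbb E[16^{\mathcal N}]\le2^b$, which completes the proof of (24).
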